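\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\FK}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ta}{\widetilde{\alpha}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
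\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Minimal Exponents of Moment Maps and\\ Representation Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

We determine the minimal exponent of the variety of representations of a surface group of genus $g\geq 2$ in any connected complex reductive group $G$. For simple $G$ with dual Coxeter number $h^\vee$ it exceeds the codimension by $2(g-1)(h^\vee-1)$, less one in type $A$. This decides for every $k$ whether these varieties have $k$-rational or $k$-Du Bois singularities. We solve the same problem for the moment maps of totally negative quivers, and we find the exact exponential rate at which the normalized number of representations in $G(\BZ/p^m)$ converges.

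All three results rest on one computation. Exchanging two of the three variables in the equation of a moment map turns its minimal exponent into a log canonical threshold. Jet schemes then reduce this threshold to a sharp inequality for subalgebras of simple Lie algebras.

\medskip
\textbf{Keywords:} Representation Varieties, Moment Maps, Minimal Exponents, Higher Rational Singularities, Jet Schemes, Representation Zeta Functions.

\section*{Introduction}

A theorem of Aizenbud and Avni \cite{AA16} says that the variety $\Hom(\pi,G)$, where $\pi$ is the fundamental group of a closed orientable surface and $G$ a complex semisimple group, has rational singularities once the genus $g$ is large enough. Glazer and Hendel \cite{GH24} lowered the bound to $g\geq 4$. The optimal bound $g\geq 2$ was reached by Budur \cite{Bu21} for $\GL_n$ and $\SL_n$, and by Herbig, Schwarz and Seaton \cite{HSS24} for all $G$. Vernet \cite{Ve22} extended Budur's theorem to the moment maps of totally negative quivers.

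Rational singularities are the case $k=0$ of the hierarchy of $k$-rational and $k$-Du Bois singularities \cite{FL24,MP22}, which measures up to which degree the K\"ahler differentials have the Hodge theoretic properties they have on a smooth variety. For a local complete intersection $Z$ of codimension $r$ in a smooth variety $Y$, the whole hierarchy is governed by the minimal exponent $\ta(Y,Z)$ of Chen, Dirks, Musta\c{t}\u{a} and Olano \cite{CDMO24}. We call
\[ \ex(Z)=\ta(Y,Z)-r \]
the \textit{excess} of $Z$. It does not depend on $Y$, and by \cite[Theorem F]{MP22}, \cite[Theorem 1.3]{CDMO24} and \cite[Theorem 1.1]{CDM24a} we have for every integer $k\geq 0$
\begin{equation}\label{hier} Z \text{ is $k$-Du Bois} \iff \ex(Z)\geq k, \qquad Z \text{ is $k$-rational} \iff \ex(Z)>k. \end{equation}

In this language the theorems above say $\ex>0$, and they leave open where in the hierarchy these varieties lie. Few minimal exponents are known in higher codimension. The main families are cones over smooth complete intersections \cite{CDM24b} and semi-quasihomogeneous or non-degenerate complete intersections \cite{Le26}. In this paper we compute the excess for all the representation varieties and quivers above.

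Section \ref{general} collects background material and a counting lemma for roots. Section \ref{moment} contains the main estimates, which are applied to surface groups in Section \ref{surface} and to quivers in Section \ref{quiver}. The results are as follows.

\subsubsection*{Minimal Exponents of Moment Maps}

Let a Lie algebra $\h$ act on a vector space $V$, with moment map $\mu:V\times V^*\to\h^*$. The fiber $\mu^{-1}(0)$ is known to be controlled by the equation $Xv=0$ on $\h\times V$. For dimensions this is used by Crawley-Boevey \cite{CB01}. For point counts it is a Fourier transform identity, due to Hausel \cite{Ha06} over finite fields and to Wyss \cite[Section 4.3]{Wy17} over local fields. Proposition \ref{dual} is a version for minimal exponents: $\ta(V\times V^*,\mu^{-1}(0))$ is the log canonical threshold of $\{Xv=0\}$ on the open set $X\neq 0$. It follows by combining a theorem of \cite{CDMO24} with one of Musta\c{t}\u{a} \cite{Mu22}. A related comparison, between determinantal loci and their incidence varieties, is due to Bath and Musta\c{t}\u{a} \cite{BM26}.

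Log canonical thresholds can be read off from dimensions of jet schemes. The main work is to bound these dimensions without any loss, which we do in Propositions \ref{lower} and \ref{lie}.

\subsubsection*{Representation Varieties of Surface Groups}

For a simple Lie algebra $\g$ with dual Coxeter number $h^\vee$ put $\delta=1$ if $\g$ is of type $A$ and $\delta=0$ otherwise, and define
\[ \kappa_g(\g)=2(g-1)(h^\vee-1)-\delta. \]
For semisimple $\g$ let $\kappa_g(\g)$ be the minimum over the simple factors.

\begin{thm}\label{thmA} Let $g\geq 2$, let $G$ be a connected complex reductive group which is not a torus, and let $\g$ be the Lie algebra of its derived group. Then
\[ \ex(\Hom(\pi,G))=\kappa_g(\g). \]
Hence $\Hom(\pi,G)$ is $k$-Du Bois if and only if $k\leq\kappa_g(\g)$, and $k$-rational if and only if $k<\kappa_g(\g)$.
\end{thm}

Aizenbud and Avni related rational singularities to the convergence at $s=2g-2$ of the representation zeta function $\zeta_\Gamma(s)=\sum_\chi\chi(1)^{-s}$, where $\chi$ runs over the continuous irreducible characters of a compact $p$-adic group $\Gamma$. The excess turns out to be the speed of this convergence.

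\begin{thm}\label{thmB} Let $g\geq2$, let $G$ be a non-trivial split semisimple group over $\BZ$ with complex Lie algebra $\g$, and let $p$ be an odd prime. As $m\to\infty$ we have
\[ \zeta_{G(\BZ_p)}(2g-2)-\frac{|\Hom(\pi,G(\BZ/p^m))|}{|G(\BZ/p^m)|^{2g-1}}=p^{-\kappa_g(\g)m+o(m)}. \]
\end{thm}

\subsubsection*{Totally Negative Quivers}

Let $Q$ be a quiver with vertex set $I$, with $g_i$ loops at $i$ and with $r_{ij}=r_{ji}$ arrows, of either direction, between $i\neq j$. It is \textit{totally negative} if all $g_i\geq 2$ and all $r_{ij}\geq 1$. For dimension vectors $\be,\bff$ put
\[ \langle\be,\bff\rangle=\sum_i(2g_i-2)e_if_i+\sum_{i\neq j}r_{ij}e_if_j. \]

\begin{thm}\label{thmC} Let $Q$ be totally negative, let $\bd$ be a dimension vector with $\sum_i d_i\geq 2$, and let $\mu_{\bd}$ be the moment map on the representations of the doubled quiver. Then
\[ \ex(\mu_{\bd}^{-1}(0))=\min\langle\be,\bff\rangle-1, \]
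where the minimum is over all decompositions $\bd=\be+\bff$ into non-zero dimension vectors.
\end{thm}

The right hand side is positive unless $\bd=(1,1)$ on two vertices joined by one arrow, which recovers Vernet's theorem. Corollary \ref{k3} gives an application to sheaves on K3 surfaces.

\section{Generalities}\label{general}

\subsection{Minimal exponents}\label{minexp}

Unless stated otherwise we work over $\BC$, and zero loci carry their scheme structure. The minimal exponent $\ta(F)$ of a non-zero, non-invertible function $F$ on a smooth variety is minus the largest root of $b_F(s)/(s+1)$, where $b_F$ is the Bernstein--Sato polynomial. We rely on the following three results, the first of which may serve as the definition of $\ta(Y,Z)$.

\begin{thm}\label{known} Let $Y$ be a smooth irreducible variety and $\emptyset\neq Z\subsetneq Y$ the zero scheme of functions $f_1,\dots,f_r$. Put $F=\sum_iy_if_i$ on $Y\times\BA^r$.
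\begin{enumerate}
\item[(i)] \textup{\cite[Theorem 1.1]{CDMO24}} If $Z$ has pure codimension $r$, then $\ta(Y,Z)=\ta(F_{|Y\times(\BA^r\setminus 0)})$.
\item[(ii)] \textup{\cite[Corollary 1.2]{Mu22}} For any $Z$ we have $\lct(Y,Z)=\ta(F)$.
\item[(iii)] \textup{\cite[Corollary 0.2]{Mu02}} For any $Z$ we have
\[ \lct(Y,Z)=\inf_{m\geq1}\frac1m\codim\big(Z(\BC[t]/t^m),\,Y(\BC[t]/t^m)\big). \]
\end{enumerate}
\end{thm}

The excess is independent of the embedding by \cite[Proposition 4.14]{CDMO24}, and it is $\infty$ if $Z$ is smooth. For $z\in Z$ we write $\ex_z(Z)$ for the excess of a sufficiently small neighborhood of $z$. This function is lower semicontinuous, with minimum $\ex(Z)$. So if an algebraic group acts on $Z$, the minimum is attained on a closed orbit. For a cone it is attained at the vertex.

A smooth morphism $Z'\to Z$ is locally the restriction of a smooth morphism of ambient varieties, and local Bernstein--Sato polynomials are invariant under smooth pullback. Hence so is $\ex_z$. By Artin approximation $\ex_z(Z)$ then depends only on the completed local ring of $Z$ at $z$.

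\subsection{Sums of positive roots}

Let $\Phi$ be an irreducible reduced root system of rank $r$, with positive roots $\Phi^+$, half sum $\rho$ and highest root $\theta$. We write $\hgt$ for the height of a root or coroot, so that $h^\vee=\hgt(\theta^\vee)+1$. The set
\[ \Xi=\{\alpha\in\Phi\ |\ \langle\alpha,\theta^\vee\rangle=1\} \]
consists of the positive roots other than $\theta$ which are not orthogonal to $\theta$. Pairing $2\rho$ with $\theta^\vee$ gives
\begin{equation}\label{xi} |\Xi|=2h^\vee-4. \end{equation}

For $\gamma\in\Phi^+$ let $D(\gamma)$ be the number of unordered pairs of positive roots with sum $\gamma$, and put $N(k)=|\{\gamma\in\Phi^+\ |\ D(\gamma)>k\}|$.

\begin{lemma}\label{roots} For every integer $k\geq 0$ we have
\[ r+2k+N(k)\geq 2h^\vee-2, \]
unless $(\Phi,k)$ is one of $(A_1,0)$, $(A_2,0)$, $(G_2,1)$. In these three cases the left hand side is $2h^\vee-3$.
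\end{lemma}

\begin{proof} For $A_1,A_2,G_2$ we have $h^\vee=2,3,4$, and the lists of non-zero values of $D$ are $\emptyset$, $(1)$ and $(1,1,1,2)$. This proves the lemma for these types, which we now exclude.

For $\gamma\in\Phi^+$ let $I_\gamma$ be the set of positive roots $\alpha\neq\gamma$ with $s_\gamma\alpha<0$. The involution $-s_\gamma$ partitions $I_\gamma$ into pairs, and
\[ \gamma+\sum_{\alpha\in I_\gamma}\alpha=\rho-s_\gamma\rho=\hgt(\gamma^\vee)\gamma. \]
If $\gamma$ is long, which includes the simply laced case, each pair has sum $\gamma$. So there are $\hgt(\gamma^\vee)-1$ pairs and $D(\gamma)\geq\hgt(\gamma^\vee)-1$.

If $\gamma$ is short, the same argument in the dual root system shows that there are $\hgt(\gamma)-1$ pairs. A pair of short roots has sum $\gamma$. A pair $\{\alpha,\alpha'\}$ of long roots has sum $2\gamma$. Then one of the opposite short roots $\gamma-\alpha$, $\gamma-\alpha'$ is positive, which gives a decomposition of $\gamma$ involving $\alpha$ or $\alpha'$. Different pairs give different decompositions, so $D(\gamma)\geq\hgt(\gamma)-1$.

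Put $a=h^\vee-2$. We claim that there are $a+b$ distinct roots on which $D$ is at least $1,2,\dots,a,1,2,\dots,b$ respectively, with $b$ as follows.
\[
\begin{array}{c|cccccccc}
\Phi & A_{r\geq3} & B_{r\geq2} & C_{r\geq 3} & D_{r\geq4} & E_6 & E_7 & E_8 & F_4\\ \hline
h^\vee & r+1 & 2r-1 & r+1 & 2r-2 & 12 & 18 & 30 & 9\\
b & r-2 & r-1 & 2r-3 & 2r-6 & 7 & 12 & 22 & 7
\end{array}
\]
In the simply laced case the number of roots of height $j$ is the number of exponents $\geq j$ \cite{Ko59}, and $a+1,b+1$ are the two largest exponents. In the other cases $b+1$ is the height of the highest short root, and short roots occur in all smaller heights. Dually, $\hgt(\gamma^\vee)$ takes all the values $1,\dots,a+1$ on long roots. This proves the claim.

It follows that $N(k)\geq(a-k)+(b-k)$, and we conclude since $r+b\geq h^\vee$ in every column.
\end{proof}

\section{Minimal Exponents of Moment Maps}\label{moment}

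In Section \ref{transp} we express the minimal exponent of a moment map as a log canonical threshold, which at once gives upper bounds. Section \ref{shad} gives a lower bound in terms of certain subalgebras attached to jets. The inequality for subalgebras that makes the two bounds agree is proved in Section \ref{subalg}.

\subsection{The transposed equation}\label{transp}

Let $\h\neq0$ be a Lie algebra and $V$ an $\h$-module, both of finite dimension. The moment map $\mu:V\times V^*\to\h^*$ is given by $\langle\mu(v,w),X\rangle=\langle Xv,w\rangle$. Put $Y=(\h\setminus 0)\times V$ and
\[ \FK=\{(X,v)\in Y\ |\ Xv=0\}. \]

\begin{prop}\label{dual} Assume $\codim(\FK,Y)\geq\dim\h$. Then $\mu^{-1}(0)$ is a complete intersection of codimension $\dim\h$, and
\[ \ex(\mu^{-1}(0))=\lct(Y,\FK)-\dim\h. \]
In particular, if $S\subset\h\setminus0$ is a non-empty subvariety whose elements act on $V$ with rank $R$, then
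\begin{equation}\label{upper} \ex(\mu^{-1}(0))\leq R-\dim S. \end{equation}
\end{prop}

\begin{proof} Let $V_k\subset V$ be the locus where the stabilizer in $\h$ has dimension $k$. The assumption gives $\dim V_k+k\leq\dim V$ whenever $V_k\neq\emptyset$. The fiber of $\mu^{-1}(0)$ over $v\in V_k$ is the annihilator of $\h v$, of dimension $\dim V-\dim\h+k$. So $\dim\mu^{-1}(0)\leq 2\dim V-\dim\h$, which is the first statement.

Now consider $F(X,v,w)=\langle Xv,w\rangle$ on $(\h\setminus0)\times V\times V^*$. As a linear form in $X$, its coefficients are the components of $\mu$. So $\ta(F)=\ta(V\times V^*,\mu^{-1}(0))$ by Theorem \ref{known}(i). As a linear form in $w$, its coefficients are the equations of $\FK$. So $\ta(F)=\lct(Y,\FK)$ by Theorem \ref{known}(ii).

Finally, the part of $\FK$ over $S$ has codimension $\dim\h-\dim S+R$ in $Y$, and \eqref{upper} follows from Theorem \ref{known}(iii) with $m=1$.
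\end{proof}

\subsection{Shadows}\label{shad}

Let $\g$ be a semisimple Lie algebra with Killing form $(\ ,\ )$. For any Lie algebra $\fa$ we write $\fa^\ab=\fa/[\fa,\fa]$. The following notion is a Lie algebra version of the shadows of Avni, Klopsch, Onn and Voll \cite{AKOV16}.

\begin{defn} For $X\in\g[[t]]$ and $j\geq0$ let $L_j=\{u\in\g[[t]]\ |\ [X,u]\equiv0 \bmod t^j\}$. The $j$-th \textit{shadow} $\fa_j=\fa_j(X)\subset\g$ is the set of constant terms of elements of $L_j$.
\end{defn}

The shadows form a chain of subalgebras $\g=\fa_0\supset\fa_1\supset\dots$, and $\fa_j$ depends only on $X$ modulo $t^j$.

\begin{lemma}\label{form}
\begin{enumerate}
\item[(i)] There is an alternating form $\omega_j$ on $\fa_j$ with radical $\fa_{j+1}$, such that replacing $X$ by $X+t^jZ$, with $Z\in\g$, adds $(Z,[\ ,\ ])$ to $\omega_j$.
\item[(ii)] Every $\fa_j$ has even codimension in $\g$.
\item[(iii)] If $X\not\equiv0\bmod t^j$, then $\fa_j$ centralizes a non-zero element of $\g$.
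\end{enumerate}
\end{lemma}

\begin{proof} Consider the alternating form $\omega(u,v)=(X,[u,v])$ on $\g[[t]]$. Then $L_j$ is the set of $u$ with $\omega(u,\cdot)\equiv0\bmod t^j$. For $u,v\in L_j$ the coefficient of $t^j$ in $\omega(u,v)$ vanishes if $u$ or $v$ lies in $t\g[[t]]$. It therefore defines a form $\omega_j$ on $\fa_j$, which depends on $X$ as stated.

Choose a $\BC[[t]]$-basis of $\g[[t]]$ in which $\omega$ is a direct sum of a zero block and of blocks $t^c\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Give the zero block the exponent $c=\infty$. Then $\fa_j$ is spanned by the constant terms of the basis vectors with $c\geq j$, and the radical of $\omega_j$ by those with $c\geq j+1$. This proves (i), and (ii) follows.

For (iii), notice that $\fa_j$ centralizes the first non-zero coefficient of $X$.
\end{proof}

Now let $\h\neq0$ be the Lie algebra of a reductive subgroup of the adjoint group of $\g$. Then $\g=\h\oplus\h^\perp$, and $\g$ is a semisimple $\h$-module. Fix $\h$-submodules $P_1,\dots,P_s$ of $\g$ and put
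\[ V=\h\oplus P_1\oplus\dots\oplus P_s. \]
For a subalgebra $\fa\subset\g$ define
\[ \Lambda(\fa)=\sum_{i=1}^s\codim(\fa\cap P_i,P_i)-\dim\fa^\ab. \]

\begin{prop}\label{lower} Let $c\geq0$. Assume $\Lambda(\fa_j(X))\geq c$ for all $j\geq1$ and all $X\in\h[[t]]$ with $X(0)\neq0$. Then $\codim(\FK,Y)\geq\dim\h$, so that Proposition \ref{dual} applies to $V$, and $\ex(\mu^{-1}(0))\geq c$.
\end{prop}

The proof applies to each coefficient of $X$ the classical fact that families of orbits of constant dimension move orthogonally to the derived algebra of the stabilizer, see for example \cite{Iz14}.

\begin{proof} By Theorem \ref{known}(iii) and Proposition \ref{dual} it is enough to show for all $m\geq 1$ that
\begin{equation}\label{goal} \dim\FK(\BC[t]/t^m)\leq m(\dim V-c). \end{equation}

Let $X\in\h[t]/t^m$, and let $P$ be one of $\h,P_1,\dots,P_s$. Since $P$ has an $\h$-stable complement, $\fa_j\cap P$ is the set of constant terms of $L_j\cap P[[t]]$. The kernels $K_j$ of $\ad X$ on $P[t]/t^j$ thus fit into exact sequences
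\[ 0\to K_{j-1}\xrightarrow{\ t\ }K_j\to\fa_j\cap P\to0. \]
So the kernel of $X$ on $V[t]/t^m$ has dimension
\begin{equation}\label{kerdim} \sum_{j=1}^m\Big(\dim(\fa_j\cap\h)+\sum_i\dim(\fa_j\cap P_i)\Big). \end{equation}

Partition the $X$ with $X(0)\neq0$ into finitely many constructible sets according to the dimensions of $\fa_j$, $\fa_j^\ab$, $\fa_j\cap\h$ and $\fa_j\cap P_i$ for $1\leq j\leq m$. Let $S$ be one of these sets and $S_j$ its image modulo $t^j$. We bound the fibers of $S_j\to S_{j-1}$.

Such a fiber is a constructible set of values $Z\in\h$ for the coefficient of $t^{j-1}$. It is a finite union of smooth locally closed subvarieties $T$. By Lemma \ref{form}(i) the shadow $\fa_j$ belonging to $Z$ is the radical of a form
\[ \omega^Z=\omega^0+(Z,[\ ,\ ]) \]
on the fixed space $\fa_{j-1}$. This form has constant rank on $T$, so the radicals form a vector bundle on $T$. Differentiate the identity $\omega^Z(u,v)=0$ for local sections $u,v$ of this bundle. The terms containing a derivative of $u$ or $v$ vanish, because the other argument lies in the radical. What remains says that the tangent space of $T$ at $Z$ is orthogonal to $[\fa_j,\fa_j]$.

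The orthogonal projection $\g\to\h$ maps $\fa_j$ onto $\fa_j\cap\h$. So the image of $[\fa_j,\fa_j]$ has dimension at least $\dim(\fa_j\cap\h)-\dim\fa_j^\ab$, and this number is a lower bound for the codimension of $T$ in $\h$. Summing over $j$ we obtain
\[ \dim S\leq\sum_{j=1}^m\big(\dim\h-\dim(\fa_j\cap\h)+\dim\fa_j^\ab\big). \]
Adding \eqref{kerdim}, the part of $\FK(\BC[t]/t^m)$ over $S$ has dimension at most $\sum_j(\dim V-\Lambda(\fa_j))$. This proves \eqref{goal}.
\end{proof}

\subsection{Subalgebras with a non-zero centralizer}\label{subalg}

\begin{prop}\label{lie} Let $\g$ be simple and $\fa\subset\g$ a subalgebra of even codimension which centralizes a non-zero element of $\g$. Then
\[ \codim\fa\geq2h^\vee-2\qquad\text{and}\qquad\codim\fa-\dim\fa^\ab\geq2h^\vee-2-\delta. \]
\end{prop}

Adding $g-2$ times the first inequality to the second and using Lemma \ref{form}, we get the form in which the proposition will be applied.

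\begin{cor}\label{shadineq} Let $\g$ be simple, $g\geq2$ and $X\in\g[[t]]$ with $X\not\equiv0\bmod t^j$. Then
\[ (g-1)\codim\fa_j-\dim\fa_j^\ab\geq\kappa_g(\g). \]
\end{cor}

The proof begins by degenerating $\fa$ to a Borel stable subspace, a device used by Draisma, Kraft and Kuttler \cite{DKK06} and in \cite{HSS24} for linear subspaces of null cones.

\begin{proof}[Proof of Proposition \ref{lie}] Fix a Borel subgroup $B$ of the adjoint group and a Cartan subalgebra $\ft$ of its Lie algebra, with root system $\Phi$ of rank $r$. Consider the pairs $(\fa_1,\ell)$, where $\fa_1$ is a subalgebra with $\dim\fa_1=\dim\fa$ and $\dim[\fa_1,\fa_1]\leq\dim[\fa,\fa]$, and $\ell\subset\g$ is a line centralized by $\fa_1$. They form a non-empty projective variety, on which $B$ has a fixed point by Borel's theorem. So we may assume that $\fa$ is $B$-stable and centralizes $\g_\theta$. The first inequality follows, as $\dim[\g,\g_\theta]=|\Xi|+2=2h^\vee-2$.

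Both $\fa$ and $\fa'=[\fa,\fa]$ are $B$-stable. In particular they are sums of root spaces and of $\ft_0=\fa\cap\ft$ and $\ft_1=\fa'\cap\ft$ respectively. Define the weight of a root by
\[ w(\alpha)=\begin{cases}2&\text{if }\g_\alpha\not\subset\fa,\\ 1&\text{if }\g_\alpha\subset\fa',\\ 0&\text{otherwise.}\end{cases} \]
Then $\alpha$ contributes $w(\alpha)-1$ to $\Delta=\codim\fa-\dim\fa^\ab$. Let $\Sigma=\{\alpha\in\Phi^+\ |\ \g_{-\alpha}\subset\fa\}$. For $\alpha\in\Sigma$ the whole copy of $\fsl_2$ belonging to $\alpha$ lies in $\fa$ by $B$-stability, and hence in $\fa'$. So $w(\pm\alpha)=1$ and $\alpha^\vee\in\ft_1$. For the other positive roots $w(-\alpha)=2$. Therefore
\begin{equation}\label{Delta} \Delta=\sum_{\alpha\in\Phi^+\setminus\Sigma}w(\alpha)+(r-\dim\ft_0)-\dim\ft_0/\ft_1. \end{equation}
If a positive root $\alpha$ does not vanish on $\ft_0$, then $\g_\alpha=[\ft_0,\g_\alpha]$ lies in $\fa$ by $B$-stability, and hence in $\fa'$. So
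\begin{equation}\label{wone} w(\alpha)=1\quad\text{for all }\alpha\in\Phi^+\text{ with }\alpha_{|\ft_0}\neq0. \end{equation}

The roots vanishing on $\ft_0$ form a root system containing $\theta$. Let $\Psi$ be its irreducible component containing $\theta$. It has highest root $\theta$ and $\rk\Psi\leq r-\dim\ft_0$, and we write $h^\vee_\Psi$ for its dual Coxeter number. We use three disjoint subsets of $\Phi^+\setminus\Sigma$.
\begin{enumerate}
\item[(a)] The set $\Psi^+$. It avoids $\Sigma$, since $\alpha^\vee\in\ft_0$ for $\alpha\in\Sigma$.
\item[(b)] The set $\Xi\setminus\Psi$, which has $2h^\vee-2h^\vee_\Psi$ elements by \eqref{xi}. It avoids $\Sigma$, since $[\g_{-\alpha},\g_\theta]\neq0$ for $\alpha\in\Xi$. A root of $\Xi$ vanishing on $\ft_0$ lies in $\Psi$, so all roots in $\Xi\setminus\Psi$ have weight $1$ by \eqref{wone}.
\item[(c)] The simple roots outside $\Sigma$ which are orthogonal to $\theta$ and do not vanish on $\ft_0$. They have weight $1$, and there are at least $\dim\ft_0/\ft_1-\delta$ of them. Indeed, by the extended Dynkin diagram, $\theta$ and the simple roots orthogonal to it span a subspace of codimension at most $\delta$ in $\ft^*$. So at least $\dim\ft_0-\delta$ of these simple roots are non-zero on $\ft_0$. On the other hand at most $\dim\ft_1$ simple roots lie in $\Sigma$.
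\end{enumerate}
With $\Omega=\rk\Psi+\sum_{\alpha\in\Psi^+}w(\alpha)$, equation \eqref{Delta} now gives
\[ \Delta\geq\Omega+2h^\vee-2h^\vee_\Psi-\delta. \]
We are done if $\Omega\geq2h_\Psi^\vee-2$, so assume the contrary.

Let $k$ be the number of roots of weight $2$ in $\Psi^+$. The pairs in $\Psi^+$ with a given sum $\gamma$ are disjoint. If there are more than $k$ of them, one consists of two roots of $\fa$, and then $w(\gamma)=1$. Hence $\Omega\geq\rk\Psi+2k+N(k)$, with $N$ computed in $\Psi$. By Lemma \ref{roots}, $(\Psi,k)$ is one of the three exceptions and $\Omega=2h^\vee_\Psi-3$.

Suppose first $\ft_0=0$. Then $\Psi=\Phi$, $\Sigma=\emptyset$ and $\Delta=\Omega=2h^\vee-3$. For $A_1$ and $A_2$ this is the required bound. In the case $(G_2,1)$ we would have $\codim\fa=9$, which is not even.

Suppose now $\ft_0\neq0$. Then $\rk\Psi<r$, so $\Psi$ is not of type $G_2$. Thus $\Psi$ is $A_1$ or $A_2$, and $\Omega=2h^\vee_\Psi-3$ forces its simple roots to have weight $0$. Since $\theta$ involves all $r$ simple roots of $\Phi$, some simple root $\beta$ of $\Psi$ is not simple in $\Phi$. As $\langle\beta,\theta^\vee\rangle>0$, we can write $\beta=\alpha+\gamma$ with $\alpha\in\Xi$ and $\gamma\in\Phi^+$. If $\alpha$ were in $\Psi$ then so would be $\gamma$, which is impossible because $\beta$ is simple in $\Psi$. So $\g_\alpha\subset\fa'$ by (b). But then $\g_\beta=[\g_\gamma,\g_\alpha]\subset\fa'$ by $B$-stability, contradicting $w(\beta)=0$.
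\end{proof}

\begin{rem} The parity assumption cannot be dropped. In type $G_2$ the Heisenberg subalgebra with roots $\Xi\cup\{\theta\}$ has $\codim\fa-\dim\fa^\ab=9-4<6$.
\end{rem}

\section{Representation Varieties of Surface Groups}\label{surface}

Throughout this section $g\geq2$. We first treat the moment maps which occur as local models of $\Hom(\pi,G)$ and deduce Theorem \ref{thmA}. In Section \ref{padic} the same log canonical threshold gives Theorem \ref{thmB}.

\subsection{Local models}

\begin{thm}\label{models} Let $\g$ be semisimple, $\h\neq0$ the Lie algebra of a reductive subgroup of the adjoint group, and $\mu$ the moment map of the $\h$-module $V=\h\oplus\g^{\oplus(g-1)}$. Then $\mu^{-1}(0)$ is a complete intersection with
\[ \ex(\mu^{-1}(0))\geq\kappa_g(\g), \]
and equality holds for $\h=\g$.
\end{thm}

\begin{proof} Here $\Lambda(\fa)=(g-1)\codim\fa-\dim\fa^\ab$. The shadow $\fa_j(X)$ is the direct sum of the shadows of the components of $X$ in the simple factors $\g_i$ of $\g$, and $\Lambda$ is additive. A component which vanishes modulo $t^j$ has shadow $\g_i$ and contributes $0$. Any other component contributes at least $\kappa_g(\g_i)>0$ by Corollary \ref{shadineq}, and there is such a component if $X(0)\neq0$ and $j\geq1$. So Proposition \ref{lower} applies with $c=\kappa_g(\g)$.

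Now let $\h=\g$, so that $V=\g^{\oplus g}$, and choose a factor $\g_i$ with $\kappa_g(\g_i)=\kappa_g(\g)$. If $\g_i=\fsl_n$, let $S\subset\g_i$ be the set of semisimple elements with eigenvalues $(n-1)a,-a,\dots,-a$ for some $a\neq0$. Otherwise let $S$ be the orbit of a highest root vector of $\g_i$. In both cases $\dim S=2h^\vee-2+\delta$, and the elements of $S$ act on $V$ with rank $g(2h^\vee-2)$. So \eqref{upper} gives $\ex(\mu^{-1}(0))\leq\kappa_g(\g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}] Let $\phi\in\Hom(\pi,G)$ have closed conjugation orbit, and let $\pi$ act on $\g$ through $\phi$. The stabilizer of $\phi$ is reductive. Its image $H$ in the adjoint group has Lie algebra $\h=H^0(\pi,\g)$. By the theorem of Goldman--Millson and Simpson (\cite{GM88}, and \cite[Theorem 10.4]{Si94} together with the Riemann--Hilbert correspondence), the completed local ring of $\Hom(\pi,G)$ at $\phi$ is that of $C\times\BA^n$ at the origin for some $n$, where
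\[ C=\{\eta\in H^1(\pi,\g)\ |\ [\eta,\eta]=0\text{ in }H^2(\pi,\g)\}. \]
The center of $G$ contributes only to the factor $\BA^n$.

Poincar\'e duality and the Killing form identify $H^2(\pi,\g)$ with $\h^*$ and give an $H$-invariant symplectic form $\sigma$ on $H^1(\pi,\g)$, such that $\langle[\eta,\eta],X\rangle=\sigma(X\eta,\eta)$ for $X\in\h$. So $C$ is the zero fiber of the moment map of $H^1(\pi,\g)$. If $\h=0$ it is smooth, so assume $\h\neq0$.

The cohomology of $\pi$ is computed by a complex of $H$-modules $\g\to\g^{\oplus2g}\to\g$. Since $H$ is reductive and $\g$ and $\h$ are self-dual, we get
\[ H^1(\pi,\g)\cong\h^{\oplus2}\oplus\g^{\oplus(2g-2)}\cong V\oplus V^*, \]
with $V$ as in Theorem \ref{models}. This isomorphism can be chosen symplectic. Indeed, two invariant symplectic forms on the same module are related by $\sigma_2(x,y)=\sigma_1(Ax,y)$ with $A$ invertible, equivariant and self-adjoint. A square root of $A$ which is a polynomial in $A$ then carries one form to the other.

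By Theorem \ref{models} and Section \ref{minexp}, $\Hom(\pi,G)$ is a local complete intersection at $\phi$ with $\ex_\phi\geq\kappa_g(\g)$, and equality holds at the trivial representation. The locus where $\Hom(\pi,G)$ is a local complete intersection of excess at least $\kappa_g(\g)$ is open and $G$-stable. As it contains all closed orbits, it is everything. The last statement of the theorem follows from \eqref{hier}.
\end{proof}

\begin{expl} For $\GL_n$ and $\SL_n$ the excess is $2(g-1)(n-1)-1$, and for $E_8$ it is $58(g-1)$. The excess equals $1$ only if $g=2$ and $\g$ has a factor $\fsl_2$. In all other cases $\Hom(\pi,G)$ is at least $2$-rational.
\end{expl}

\subsection{Counting representations modulo prime powers}\label{padic}

Let $G$ and $p$ be as in Theorem \ref{thmB}. Write $M$ for the Lie algebra of $G$ over $\BZ_p$, and put $d=\dim\g$ and $\kappa=\kappa_g(\g)$. For the Haar measure of total mass $1$ on $M^*\times M^g$, let $v_n$ be the volume of
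\[ \{(\xi,x_1,\dots,x_g)\in(M^*\setminus pM^*)\times M^g\ |\ \xi([x_i,\cdot\,])\equiv0\bmod p^n\text{ for all }i\}. \]

\begin{lemma}\label{vol} We have $v_n=p^{-(d+\kappa)n+o(n)}$.
\end{lemma}

\begin{proof} Let $f$ be the collection of equations $\xi([x_i,\cdot\,])=0$. Under the Killing form they define the scheme $\FK$ for $\h=\g$ and $V=\g^{\oplus g}$, whose log canonical threshold is $d+\kappa$ by Proposition \ref{dual} and Theorem \ref{models}. Integrating on a log resolution shows that $\|f\|^{-s}$ is integrable on the compact set $(M^*\setminus pM^*)\times M^g$ for $0<s<d+\kappa$, see \cite{VZ08}. Hence $v_n=O(p^{-sn})$ for all such $s$.

Conversely, the variety $S$ in the proof of Theorem \ref{models} is defined and unirational over $\BQ$, so it has a smooth $\BQ_p$-point. The part of $\FK$ over $S$ is a vector bundle over $S$, of codimension $d+\kappa$ in $Y$. After scaling $\xi$ and the $x_i$, we find a non-empty $p$-adic submanifold of codimension $d+\kappa$ in $(M^*\setminus pM^*)\times M^g$ on which $f=0$. On its $p^{-n}$-neighborhood we have $f\equiv0\bmod p^n$. So $v_n\geq cp^{-(d+\kappa)n}$ for some $c>0$.
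\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}] Let $\Gamma=G(\BZ_p)$, with congruence subgroups $\Gamma_m$, and let $m\geq4$. Frobenius' formula says $|\Hom(\pi,\overline\Gamma)|=|\overline\Gamma|^{2g-1}\zeta_{\overline\Gamma}(2g-2)$ for any finite group $\overline\Gamma$. So the difference in the theorem is
\[ T_m(\Gamma)=\sum_\chi\chi(1)^{2-2g}, \]
where $\chi$ runs over the irreducible characters of $\Gamma$ whose kernel does not contain $\Gamma_m$.

Put $c=[\Gamma:\Gamma_2]$. An irreducible character $\chi$ of $\Gamma$ and a constituent $\tau$ of its restriction to $\Gamma_2$ satisfy $\tau(1)\leq\chi(1)\leq c\,\tau(1)$. Each determines the other up to at most $c$ choices, and $\Gamma_m$ lies in the kernel of both or of neither. So the ratio of $T_m(\Gamma)$ and $T_m(\Gamma_2)$ is bounded above and below independently of $m$.

The group $\Gamma_2$ is uniform with Lie lattice $L=p^2M$, and $\Gamma_m=\exp(p^mM)$. We use the orbit method \cite{JZ06,GS09}. It says that the irreducible characters of $\Gamma_2$ are the functions $|O|^{-1/2}\sum_{\psi\in O}\psi\circ\log$, one for each coadjoint orbit $O$ of continuous characters of $L$. Moreover the size of the orbit of $\psi$ is the index in $L$ of $L_\psi=\{x\in L\ |\ \psi([x,L])=1\}$. Hence
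\[ T_m(\Gamma_2)=\sum_{\psi(p^mM)\neq1}[L:L_\psi]^{-g}. \]
The characters of order $p^n$ are given by $\psi(p^2x)=e^{2\pi i\xi(x)/p^n}$, with $\xi\in M^*\setminus pM^*$ taken modulo $p^n$. Such a character is non-trivial on $p^mM$ if and only if $n\geq m-1$. Also $p^2x\in L_\psi$ if and only if $\xi([x,\cdot\,])\equiv0\bmod p^{n-2}$. Therefore
\[ T_m(\Gamma_2)=\sum_{n\geq m-1}p^{dn}v_{n-2}. \]
As $\kappa>0$, the theorem follows from Lemma \ref{vol}.
\end{proof}

\begin{rem} The Fourier identity of \cite[Section 4.3]{Wy17} shows that $\sum_i[x_i,y_i]=0$ has exactly $p^{(2g-1)dm}\big(1+\sum_{n=1}^mp^{dn}v_n\big)$ solutions in $(M/p^mM)^{2g}$. So Lemma \ref{vol} gives the same rate of convergence for the additive equation.
\end{rem}

\section{Totally Negative Quivers}\label{quiver}

For quivers the shadows come from associative algebras, and this allows us to combine the estimates of Corollary \ref{shadineq} at the different vertices. We prove Theorem \ref{thmC} in Section \ref{qshad} and use it to compute local minimal exponents of moduli spaces in Section \ref{appl}.

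\subsection{Shadows for quivers}\label{qshad}

Removing vertices if necessary, we assume all $d_i\geq1$. Put $n=\sum_id_i$ and let $\lambda=\min\langle\be,\bff\rangle$ be the minimum in Theorem \ref{thmC}. All coefficients of $\langle\ ,\ \rangle$ are at least $1$, so $\lambda\geq n-1\geq1$.

Let $W=\bigoplus_iW_i$ with $\dim W_i=d_i$, let $\g=\fsl(W)$, and let $\h\subset\g$ be the block diagonal subalgebra. Scalars act trivially on representations of $Q$, so $\mu_\bd^{-1}(0)$ is the zero fiber of the moment map for $\h$. Trivial summands of a module only multiply this fiber by an affine space. Up to such summands the space of representations is $V=\h\oplus\bigoplus P$, where the $P$ are $g_i-1$ copies of $\fsl(W_i)$ for each $i$ and one copy of $\Hom(W_i,W_j)$ for each arrow $i\to j$ with $i\neq j$. This is the situation of Section \ref{shad}.

\begin{proof}[Proof of Theorem \ref{thmC}] Proposition \ref{lower} and Lemma \ref{qlemma} below give $\ex(\mu_\bd^{-1}(0))\geq\lambda-1$.

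Given $\bd=\be+\bff$, let $S\subset\h$ be the set of semisimple elements with two eigenvalues whose eigenspaces have dimension vectors $\be$ and $\bff$. Then $\dim S=1+2\sum_ie_if_i$, and the elements of $S$ act on $V$ with rank $\sum_i2g_ie_if_i+\sum_{i\neq j}r_{ij}e_if_j$. So \eqref{upper} gives $\ex(\mu_\bd^{-1}(0))\leq\langle\be,\bff\rangle-1$.
\end{proof}

\begin{lemma}\label{qlemma} For $X=(X_i)\in\h[[t]]$ with $X(0)\neq0$ and $\ell\geq1$ we have $\Lambda(\fa_\ell(X))\geq\lambda-1$.
\end{lemma}

\begin{proof} The space $A=\BC\oplus\fa_\ell(X)$ consists of the constant terms of all $u\in\End(W)[[t]]$ commuting with $X$ modulo $t^\ell$. It is an associative algebra containing the projections $1_i$ onto the $W_i$. So $A=\bigoplus A_{ij}$ with $A_{ij}\subset\Hom(W_j,W_i)$, say of codimension $c_{ij}$. The operators $\ad X$ on $\Hom(W_j,W_i)[[t]]$ and $\Hom(W_i,W_j)[[t]]$ are transposes up to sign. They have the same elementary divisors, and so $c_{ij}=c_{ji}$. Ordering the vertices, we have
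\[ \Lambda=\Lambda(\fa_\ell(X))=\sum_i(g_i-1)c_{ii}+\sum_{i<j}r_{ij}c_{ij}+1-\dim A^\ab. \]

Call a vertex $i$ \textit{scalar} if $X_i$ is a scalar modulo $t^\ell$, and let $J$ be the set of the other vertices. Group the scalar vertices into $k$ classes according to the value of this scalar. For scalar $i,j$ we have $A_{ij}=\Hom(W_j,W_i)$ if they are in the same class, and $A_{ij}=0$ otherwise. So each class spans a full matrix algebra. Since $A_{ij}=[1_i,A_{ij}]$ for $i\neq j$, the space $A^\ab$ is spanned by the images of these matrix algebras and of the $A_{ii}$ with $i\in J$. Thus
\begin{equation}\label{q1} \dim A^\ab\leq k+\sum_{i\in J}\dim A_{ii}^\ab. \end{equation}
For $i\in J$ we have $d_i\geq2$, and Corollary \ref{shadineq} for the traceless part of $X_i$ gives
\begin{equation}\label{q2} (g_i-1)c_{ii}-\dim A_{ii}^\ab\geq(2g_i-2)(d_i-1)-2\geq0. \end{equation}

Assume first $J=\emptyset$. Then $k\geq2$, because $X(0)$ is not a scalar. If $\bd_1,\dots,\bd_k$ are the dimension vectors of the classes, then
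\[ \Lambda\geq\frac12\sum_{s=1}^k\langle\bd_s,\bd-\bd_s\rangle+1-k\geq\lambda-1+(k-2)\Big(\frac\lambda2-1\Big). \]
This is enough, since $k\geq3$ implies $\lambda\geq n-1\geq2$.

Assume now $J\neq\emptyset$. Let $a<\ell$ be maximal such that every $X_j$ is a scalar modulo $t^a$, and choose $i\in J$ such that $X_i$ is not a scalar modulo $t^{a+1}$. Subtracting a scalar power series from $X$ does not change $A$, so we may assume $X_i=t^aY$ with $Y(0)$ not a scalar. We claim
\begin{equation}\label{q3} c_{ij}\geq d_j\quad\text{for all }j\neq i. \end{equation}
If $X_j\not\equiv0\bmod t^a$, its first non-zero coefficient is a scalar and $A_{ij}=0$. Otherwise $X_j=t^aY'$, and $A_{ij}$ lies in the kernel of $u\mapsto Y(0)u-uY'(0)$. In a basis triangularizing $Y'(0)$ this operator is block triangular, with $d_j$ diagonal blocks of the form $Y(0)-z$, $z\in\BC$. These blocks are non-zero, so its rank is at least $d_j$. This proves \eqref{q3}.

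Pairs of scalar vertices in different classes contribute at least $\binom k2$ to $\Lambda$. Let $\be$ be the unit vector at $i$. Combining \eqref{q1}, \eqref{q2} and \eqref{q3} gives
\[ \Lambda\geq(2g_i-2)(d_i-1)-2+\sum_{j\neq i}r_{ij}d_j+\binom k2+1-k=\langle\be,\bd-\be\rangle-1+\binom k2-k. \]
This proves the lemma if $k=0$. If $k\geq1$ we have $\binom k2-k\geq-1$, so it suffices to show that \eqref{q1} or one of the inequalities \eqref{q3} is strict.

Take a scalar vertex $j$ and suppose $c_{ij}=d_j$. Since $A_{ij}$ and $A_{ji}$ are modules over $A_{jj}=\End(W_j)$, there are a hyperplane $U\subset W_i$ and a line $U'\subset W_i$ with
\[ A_{ij}=\Hom(W_j,U),\qquad A_{ji}=\Hom(W_i/U',W_j). \]
If $U\not\subset U'$, the products $A_{ji}A_{ij}$ span $\End(W_j)$. Then the image in $A^\ab$ of the matrix algebra of the class of $j$ lies in the image of $A_{ii}$, and \eqref{q1} is strict.

If $U\subset U'$, then $d_i=2$, and $A_{ii}$ is commutative because it centralizes $Y(0)$. Moreover $A_{ji}A_{ij}=0$, so $0\neq A_{ij}A_{ji}\subset A_{ii}\cap[A,A]$. Hence $A_{ii}^\ab\to A^\ab$ is not injective, and again \eqref{q1} is strict.
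\end{proof}

\subsection{Local minimal exponents of moduli spaces}\label{appl}

Since the excess is invariant under smooth pullback, it is defined for algebraic stacks through any smooth chart.

\begin{cor}\label{k3} Let $E=\bigoplus_iE_i^{\oplus d_i}$ be a Gieseker polystable, non-stable sheaf on a polarized K3 surface, with the $E_i$ stable and pairwise non-isomorphic. Assume $\chi(E_i,E_j)<0$ for all $i,j$. Then the excess of the moduli stack of sheaves at $E$ is
\[ \min\big(-\chi(E',E'')\big)-1, \]
where the minimum is over all decompositions $E\cong E'\oplus E''$ into non-zero sheaves.
\end{cor}

\begin{proof} By the formality theorem of Budur and Zhang \cite{BZ19}, the versal deformation space of $E$ is the completion at $0$ of the zero scheme of the Yoneda square $\mathrm{Ext}^1(E,E)\to\mathrm{Ext}^2(E,E)$. By \cite{AS18} this scheme is $\mu_\bd^{-1}(0)$ for a quiver with $2g_i-2=-\chi(E_i,E_i)$ and $r_{ij}=-\chi(E_i,E_j)$. This quiver is totally negative, and $\langle\ ,\ \rangle$ corresponds to $-\chi$. As $\mu_\bd^{-1}(0)$ is a cone, its excess at $0$ is given by Theorem \ref{thmC}.
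\end{proof}

\begin{expl} Let $\phi=\bigoplus_i\phi_i^{\oplus d_i}\in\Hom(\pi,\GL_n)$ be semisimple and reducible, with distinct irreducible $\phi_i$ of dimensions $n_1\leq n_2\leq\dots$. Up to an affine space, the cone $C$ in the proof of Theorem \ref{thmA} is $\mu_\bd^{-1}(0)$ for a quiver with $g_i=1+(g-1)n_i^2$ and $r_{ij}=(2g-2)n_in_j$. Theorem \ref{thmC} gives
\[ \ex_\phi(\Hom(\pi,\GL_n))=(2g-2)\,n_1(n-n_1)-1. \]
So among semisimple representations the global value $2(g-1)(n-1)-1$ is attained exactly at those with a one-dimensional summand.
\end{expl}

\end{document}
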